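\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\renewcommand{\Re}{\mathop{\rm Re}\nolimits}
\renewcommand{\Im}{\mathop{\rm Im}\nolimits}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CI}{C^\infty}
\newcommand{\CIc}{C^\infty_{\rm c}}
\newcommand{\OO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\one}{\mathbf 1}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[The rate of mixing of contact Anosov flows]{A sharp bound on the rate of mixing\\ of contact Anosov flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

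\begin{abstract}
We show that correlations of generic smooth observables under a contact Anosov flow cannot decay at an exponential rate larger than half the entropy of the contact volume, even after finitely many resonant terms are subtracted. No pinching is assumed, and equality holds in constant curvature. The proof gives a Weyl lower bound on the number of slowly decaying modes. It follows that a strip wider than half the entropy, on whose edge the resolvent is polynomially bounded, contains at least the Weyl number of Pollicott--Ruelle resonances.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact connected manifold of dimension $n=2d+1$, with a smooth contact form $\alpha$ whose Reeb field $V$ generates an Anosov flow $\varphi_t=\exp tV$. Geodesic flows in negative curvature are the basic examples. The density $dx=|\alpha\wedge(d\alpha)^d|/d!$ is invariant, so $P=\frac1iV$ is self-adjoint on $L^2(X,dx)$. We study the correlations
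\[
\rho_{f,g}(t):=\int_X(e^{-itP}f)\,g\,dx,\qquad e^{-itP}f=f\circ\varphi_{-t},\qquad f,g\in\CI(X).
\]
The resolvent $(P-\lambda)^{-1}:\CI(X)\to\mathcal D'(X)$ extends meromorphically from $\Im\lambda>0$ to $\CC$, see \cite{FS}. Its poles, counted with multiplicity, are the {\em Pollicott--Ruelle resonances}, $\Res(P)$. We put
\[
N_\gamma(r):=\#\{\mu\in\Res(P): |\Re\mu|\le r,\ \Im\mu>-\gamma\}.
\]

The {\em essential spectral gap} $\nu_1$ is the supremum of those $\gamma$ for which $N_\gamma$ is bounded. Its purpose is to describe correlations, and the quantity which does that directly is the {\em essential rate of mixing} $\nu_*\le\nu_1$. This is the supremum of those $\gamma$ for which every $\rho_{f,g}$ has an expansion
\begin{equation}
\label{eq:exp}
\rho_{f,g}(t)=\sum_{j=1}^{J}c_j\,t^{k_j}e^{-i\mu_jt}+\OO(e^{-\gamma t}),\qquad J<\infty,\quad t\to+\infty .
\end{equation}

Let $J_t(x)$ be the Jacobian of $d\varphi_t(x)$ on the unstable space, and let $\chi_{\min}$ and $\chi_{\max}$ be its extreme exponential growth rates. Liverani \cite{Li} showed that $\nu_*>0$. Tsujii \cite{Ts} obtained $\nu_*\ge\chi_{\min}/2$, see also Nonnenmacher--Zworski \cite{NZ}.

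Much less is known in the opposite direction. Jin--Zworski \cite{JZ} proved that $\nu_1<\infty$ for every Anosov flow, and Naud's appendix to that paper gives $\nu_1\le(2n+\frac32)|\Pr(2\psi^u)|$ for weakly mixing flows. Here $\Pr$ is the topological pressure and $\psi^u=-\partial_t\log J_t|_{t=0}$. The same paper shows that $N_\gamma(r)$ is not $o(r^\delta)$ when $\delta<1$ and $\gamma$ is large. Jin--Tao \cite{JT} improved this to a lower bound valid for all large $r$. These bounds are far from the upper bound $N_\gamma(r)=\OO(r^{d+1})$ of Datchev--Dyatlov--Zworski \cite{DDZ}.

The matching Weyl law is due to Faure--Tsujii \cite{FT1,FT2}. It requires the first band of resonances to be isolated, which holds under the pinching condition $\chi_{\max}-\chi_{\min}<2\lambda_{\min}$, where $\lambda_{\min}$ is the weakest expansion rate. When the bands overlap, no lower bound of this order, and no sharp upper bound on $\nu_*$, seem to be known for a given flow.

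Here we remove the pinching condition at the level of correlations. The two constants that appear are
\[
\chi:=\frac1{\Vol X}\int_X\log J_1\,dx,\qquad
W:=\frac{2\Vol X}{(d+1)(2\pi)^{d+1}}.
\]
By Pesin's formula, $\chi$ is the entropy of the normalized contact volume. Our main estimate says that about $Wr^{d+1}$ independent modes of frequency at most $r$ decay no faster than $e^{-\chi t/2}$, up to any multiple of the Ehrenfest time.

\begin{thm}
\label{thm1}
Let $N\ge0$, $K\ge1$ and $\epsilon>0$. For all sufficiently large $r$ the following holds. Suppose that $\log r\le t\le K\log r$, that $w:\RR\to\CC$ is a Borel function with $|w|\le1$ and $w=1$ on $[-r,r]$, and that $\mathcal F:H^N\to H^{-N}$ has rank at most $(1-\epsilon)Wr^{d+1}$. Then
\begin{equation}
\label{eq:main}
\|w(P)e^{-itP}-\mathcal F\|_{H^N\to H^{-N}}\ge r^{-2N}e^{-(\chi/2+\epsilon)t}.
\end{equation}
\end{thm}

To interpret the constants, take the geodesic flow of a hyperbolic surface $M$. Then $\chi=1$ and $W=\operatorname{Area}(M)/2\pi$. With finitely many exceptions, the resonances above $\Im\mu=-\frac32$ are $\pm(\lambda_j-\frac14)^{1/2}-\frac i2$, where $\lambda_j$ are the Laplace eigenvalues \cite{DFG}. Weyl's law counts $(W+o(1))r^2$ of them up to frequency $r$.

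It is essential that $K$ is arbitrary, since this makes polynomial losses in $r$ irrelevant. The first consequence is a bound on the rate of mixing.

\begin{thm}
\label{thm2}
Every contact Anosov flow satisfies
\[
\nu_*\le\chi/2 .
\]
More precisely, if $\gamma>\chi/2$ then the pairs $(f,g)$ which admit an expansion \eqref{eq:exp} form a meagre subset of $\CI(X)\times\CI(X)$. In addition, let $\mathcal B$ be any Banach space, with continuous inclusions $\CI(X)\subset\mathcal B\subset\mathcal D'(X)$, on which $e^{-iP}$ is bounded. Then the essential spectral radius of $e^{-iP}$ on $\mathcal B$ is at least $e^{-\chi/2}$.
\end{thm}

Together with \cite{Ts} this gives $\chi_{\min}/2\le\nu_*\le\chi/2$. Both bounds are attained by negatively curved locally symmetric spaces of any dimension. The second consequence concerns resonances.

\begin{thm}
\label{thm3}
Let $\gamma>\chi/2$. Suppose that, for some $N$, the resolvent has no poles on $\{\Im\lambda=-\gamma,\ |\Re\lambda|\ge N\}$ and satisfies there
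\begin{equation}
\label{eq:poly}
\|(P-\lambda)^{-1}\|_{H^N\to H^{-N}}\le N|\lambda|^N .
\end{equation}
Then
\[
\liminf_{r\to\infty}r^{-d-1}N_\gamma(r)\ge W .
\]
\end{thm}

\medskip\noindent{\bf Remarks.} 1. For a negatively curved surface $M$ with Euler characteristic $e(M)$, Katok \cite{Ka} proved that $\chi^2\le2\pi|e(M)|/\operatorname{Area}(M)$, with equality only in constant curvature. Theorem \ref{thm2} therefore shows that, among negatively curved metrics of given area, those of constant curvature are the only maximizers of $\nu_*$.

\noindent 2. Theorems \ref{thm1} and \ref{thm2} are unconditional, but Theorem \ref{thm3} is not. It uses \eqref{eq:poly}, the standard hypothesis for deriving resonance expansions. We do not exclude a strip wider than $\chi/2$ with few resonances and a superpolynomially large resolvent. In particular, we do not prove that $\nu_1\le\chi/2$.

\noindent 3. For a hyperbolic surface Naud's bound is $15/2$, while ours is the true value $1/2$. His bound applies to $\nu_1$ and to flows that are not contact. Since $|\Pr(2\psi^u)|\le\chi$, it can also be the smaller of the two for very nonuniform flows. We do not claim that $\nu_*=\chi/2$ in general.

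\medskip

The proof does not use a trace formula. We cut the time interval into boundedly many pieces, each a small multiple of $\log r$, and estimate singular values on each piece. The overlap of bands is caused by orbits with atypical Lyapunov exponents. By the ergodic theorem these orbits change the short-time propagator only by an operator of relatively small {\em rank}. Such errors may be large in norm, but their ranks only add up under composition.

Several ingredients come from earlier work. The factorization of the linearized flow into a tangential and a normal part is due to Faure \cite{Fa} and Faure--Tsujii \cite{FT2}. The gain of $J_t^{-1/2}$ near the trapped set is the mechanism of \cite{Ts,NZ}. The use of Birkhoff averages for all but a small proportion of states follows Sj\"ostrand \cite{Sj}. Lemma \ref{l:count} is a version of Landau's counting argument \cite{La}. Lemma \ref{l:aval} is modelled on the avalanche principle of Goldstein--Schlag \cite{GS}, with errors of small rank now allowed.

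\smallskip\noindent\textbf{Notation.} We write $h=1/r$, $U_t=e^{-itP}$ and $D=\frac1i\partial$. The singular values of a compact operator $T$ are $\sigma_1(T)\ge\sigma_2(T)\ge\cdots$. Unless a space is indicated, norms and $\OO$-estimates for operators refer to $L^2$. A quantity which is $\OO(h^\infty)$ is called {\em negligible}.

\section{Preliminaries}

\subsection{Contact Anosov flows}
We have $\ker\alpha=E_u\oplus E_s$, where $E_u$ and $E_s$ are continuous invariant bundles, Lagrangian for $d\alpha$, and for some $\theta>0$
\[
\|d\varphi_{-t}|_{E_u}\|+\|d\varphi_t|_{E_s}\|\le Ce^{-\theta t},\qquad t\ge0 .
\]
Fix $\Lambda\ge1+\chi+\theta$ such that $\|\varphi_t\|_{C^2}\le Ce^{\Lambda|t|}$ and $\|\varphi_t\|_{C^k}\le C_ke^{k\Lambda|t|}$ for all $k\ge1$. Put
\[
\tau_0:=\frac{\log(1/h)}{40\Lambda},\qquad\text{so that}\quad e^{\Lambda\tau}\le h^{-1/40}\ \text{ for }\tau\le\tau_0 .
\]
The function $\log J_t$ is the integral of a continuous function along orbits, and $dx$ is ergodic \cite{An}. Hence
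\begin{equation}
\label{eq:birk}
t^{-1}\log J_t\to\chi\quad\text{in measure as }t\to+\infty .
\end{equation}

We decompose covectors as
\[
\xi=\omega\alpha+\zeta,\qquad\omega=\xi(V),\qquad\zeta=\zeta_++\zeta_-,
\]
where $\zeta_+$ vanishes on $\RR V\oplus E_u$ and $\zeta_-$ vanishes on $\RR V\oplus E_s$. The lift $\Phi_t$ of $\varphi_t$ to $T^*X$ respects this decomposition. It preserves $\omega$, and as $t\to+\infty$ it expands $\zeta_+$ and contracts $\zeta_-$.

\subsection{Microlocal cutoffs}
\label{s:cut}
Throughout the paper $\frac{19}{40}<\delta<\frac12$ and $\eta:=\frac12-\delta$. Let $\Psi_\delta$ be the class of semiclassical pseudodifferential operators whose symbols satisfy, in local coordinates,
\[
|\partial_x^j\partial_\xi^k\sigma|\le C_{jk}h^{-\delta(|j|+|k|)}\langle\xi\rangle^{-|k|},
\]
see \cite[Chapters 4, 9, 14]{Zw} and \cite[\S3.1]{DG}. Distances in $T^*X$ refer to a metric locally equivalent to $|dx|^2+\langle\xi\rangle^{-2}|d\xi|^2$.

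We say that $B\in\Psi_\delta$ is {\em supported} in an $h$-dependent set if its full symbol is supported there modulo $\OO(h^\infty\langle\xi\rangle^{-\infty})$. We say that $B=1$ on a set if $1-B$ is supported outside its interior. The following facts are standard, and hold uniformly for bounded families of symbols.
\begin{itemize}
\item Operators in $\Psi_\delta$ are bounded on $L^2$. Adjoints have the same support, and a product is supported in the intersection of the supports. It is negligible if that intersection is empty.
\item For any set and any $c>0$, there is $B\in\Psi_\delta$ which equals $1$ on the set and is supported in its $ch^\delta$-neighbourhood. The symbol bounds do not depend on the set.
\item For bounded $t$, we have $U_tBU_{-t}\in\Psi_\delta$, with support transported by $\Phi_t$.
\end{itemize}

For $\rho\ge1$ and a finite union of compact intervals $I\subset\RR\setminus0$, define
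\[
\cC(\rho,I):=\{|\zeta|\le\rho h^\delta,\ \omega\in I\},\qquad
N_I:=\frac{\Vol X}{(2\pi h)^{d+1}}\int_I|\omega|^d\,d\omega .
\]
In a flow box $P=D_s$, and for $\beta\in\CIc(\RR)$ the operator $\beta(hP)$ is an average of $U_t$ concentrated at times of size $h$. So if $\beta=1$ near $I$ and $\Pi$ is supported in $\cC(\rho,I)$, then
\begin{equation}
\label{eq:spec}
\beta(hP)\Pi=\Pi+\OO(h^\infty).
\end{equation}

\subsection{Adapted charts and boxes}
\label{s:box}
We use coordinates $(z,s)=(q,p,s)$ on $\RR^{2d}\times\RR$. In a Darboux chart
\[
\alpha=ds-p\cdot dq,\qquad V=\partial_s,\qquad dx=dz\,ds,\qquad\zeta=(\xi_q+p\,\xi_s)\cdot dq+\xi_p\cdot dp .
\]
The form $\alpha$ is preserved by the translations $(q,p,s)\mapsto(q+q_0,p+p_0,s+s_0+p_0\cdot q)$. It is also preserved by any linear symplectic map in $z$, accompanied by a suitable quadratic shift of $s$. Starting from finitely many Darboux charts, we thus obtain for each $x\in X$ an {\em adapted chart}. This is a Darboux chart centred at $x$ in which $E_u(x)$ is the $q$-plane and $E_s(x)$ is the $p$-plane. Adapted charts are uniformly bounded in every $C^k$.

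Put $\ell:=h^{9/20}$ and $\ell':=h^{1/4}$. A {\em box} centred at $x$ is a set given in the adapted chart by $\Omega=Z\times[-\ell',\ell']$, where $Z$ is the image of $[-\ell,\ell]^{2d}$ under a linear map from a fixed compact subset of ${\rm GL}_{2d}(\RR)$. We write $c\,\Omega$ for its dilates in that chart.

For each $\epsilon>0$ and small $h$ there are boxes $\Omega_i$, with centres $x_i$, having the following properties.
\begin{itemize}
\item The sets $(1+\epsilon)\Omega_i$ cover $X$, the sets $2\Omega_i$ have bounded overlap, and $\sum|\Omega_i|=\Vol X+o(1)$.
\item There is a subfamily of {\em inner} boxes, of total volume $\Vol X-o(1)$, for which the sets $(1-\epsilon)\Omega_i$ are disjoint.
\end{itemize}
To see this, partition $X$ into finitely many pieces with boundaries of measure zero, each relatively compact in a Darboux chart. Tile that chart by rectangles with sides $2\ell$ in $z$ and $2\ell'$ in $s$. Keep the rectangles which meet the piece, and call inner those contained in its interior. Passing to the chart adapted to the centre of a rectangle changes $z$ affinely and shifts $s$, apart from a constant, by $\OO(\ell)=o(\ell')$. So the rectangle lies between $(1-\epsilon)\Omega_i$ and $(1+\epsilon)\Omega_i$, for a box $\Omega_i$ of the same volume.

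\subsection{The linear model}
\label{s:model}
For $G\in L^2(\RR^d_u\times\RR^d_y\times\RR_\omega)$ put
\[
\mathcal TG(q,p,s):=(2\pi h)^{-\frac{d+1}2}\iint e^{i\omega(s+p\cdot y)/h}\,G(q+y,y,\omega)\,|\omega|^{\frac d2}\,dy\,d\omega .
\]
By Plancherel's theorem $\mathcal T$ is unitary onto $L^2(\RR^n)$, and we use it to identify the two spaces. Under this identification
\begin{equation}
\label{eq:dict}
hD_s=\omega,\qquad hD_p=\omega y,\qquad h(D_q+pD_s)=-hD_y .
\end{equation}
For $\Theta\in{\rm GL}_d(\RR)$, let $L(q,p,s)=(\Theta q,\Theta^{-T}p,s)$ and $U_Lf=f\circ L^{-1}$. A change of variables gives
\begin{equation}
\label{eq:tensor}
U_L=\mathcal D_\Theta\otimes\mathcal D_\Theta,\qquad\mathcal D_\Theta f:=|\det\Theta|^{-\frac12}f(\Theta^{-1}\,\cdot\,),
\end{equation}
where the two factors act in $u$ and in $y$.

Let $\psi(y)=\varsigma^{-d/2}\psi_0(y/\varsigma)$, where $\psi_0$ is a fixed Schwartz function of $L^2$ norm one and $h^{1-\delta}/C\le\varsigma\le h^{1/2}$. Let $S_\psi$ be the orthogonal projection onto functions of the form $Q(u,\omega)\psi(y)$. It commutes with $D_s$. For $\beta\in\CIc(\RR\setminus0)$, the Schwartz kernel of $S_\psi\beta(hD_s)$ is
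\[
(2\pi h)^{-d-1}\iint e^{\frac{i\omega}h\left(s-s'-p'\cdot(q-q')+(p-p')\cdot y\right)}\psi(y)\overline{\psi(y+q-q')}\,|\omega|^d\beta(\omega)\,dy\,d\omega .
\]
On the diagonal this equals $(2\pi h)^{-d-1}\int|\omega|^d\beta\,d\omega$. It decays rapidly in $|q-q'|/\varsigma$. Integration by parts in $y$ gives rapid decay in $\varsigma|p-p'|/h$, and integration by parts in $\omega$ gives decay in $s-s'$. Since $\varsigma$ and $h/\varsigma$ are $\OO(h^\delta)$, we obtain
\begin{equation}
\label{eq:local}
\|\one_{E'}S_\psi\beta(hD_s)\one_E\|_{\rm HS}=\OO(h^\infty),
\end{equation}
whenever $E$ lies in the unit ball and each pair of points from $E$ and $E'$ satisfies $|z-z'|\ge ch^{19/40}$ or $|s-s'|\ge h^{1/3}$.

For a box $\Omega$ and $\beta\in\CIc(\RR\setminus0;[0,1])$, set
\[
\mathcal K_{\Omega,\beta}:=S_\psi\beta(hD_s)\one_\Omega,\qquad
n(\Omega,\beta):=\|\mathcal K_{\Omega,\beta}\|^2_{\rm HS}=\frac{|\Omega|}{(2\pi h)^{d+1}}\int|\omega|^d\beta^2\,d\omega .
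\]

\begin{lem}
\label{l:count}
Let $0<\epsilon<\frac12$, $\Omega'=(1+\epsilon)\Omega$, and let $\beta'\in\CIc(\RR\setminus0;[0,1])$ equal $1$ on $\supp\beta$. Write $\mathcal K=\mathcal K_{\Omega,\beta}$.
\begin{enumerate}
\item[(i)] There is an orthogonal projection $S^+$ of rank at most $n(\Omega',\beta')/(1-\epsilon)$ such that $\|(1-S^+)\mathcal K\|_{\rm HS}=\OO(h^\infty)$.
\item[(ii)] There is a subspace of dimension at least $n(\Omega,\beta)-2\epsilon\,n(\Omega',\beta')-1$ in which every $v$ can be written as $\mathcal Kv_0$ with $\|v_0\|\le\epsilon^{-1/2}\|v\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $T=\mathcal K_{\Omega',\beta'}\mathcal K_{\Omega',\beta'}^*$. Then $0\le T\le1$, and $T$ has trace $n(\Omega',\beta')$. By \eqref{eq:local},
\[
T\mathcal K=S_\psi\beta'(hD_s)\one_{\Omega'}\mathcal K=\mathcal K+\OO(h^\infty)_{\rm HS}.
\]
The projection $S^+=\one_{(1-\epsilon,1]}(T)$ satisfies $\|(1-S^+)v\|\le\epsilon^{-1}\|(1-T)v\|$, and (i) follows.

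The eigenvalues of $\mathcal K\mathcal K^*$ lie in $[0,1]$ and add up to $n(\Omega,\beta)$. By (i), those smaller than $\epsilon$ contribute at most $\epsilon\rank S^++\OO(h^\infty)$ to this sum. Hence the range of $\one_{[\epsilon,1]}(\mathcal K\mathcal K^*)$ has the properties in (ii).
\end{proof}

\subsection{Singular values of products}
Recall that $\sigma_j(T)\ge x$ exactly when $\|Tv\|\ge x\|v\|$ on some subspace of dimension $j$. Also $\sigma_{j-m}(T+E+F)\ge\sigma_j(T)-\|E\|$ if $\rank F\le m<j$.

\begin{lem}
\label{l:aval}
Let $k\ge2$, $H\ge1$ and $\mathsf N>4km$. Suppose that the compact operators $M_1,\dots,M_k$ satisfy
\begin{gather*}
M_j=A_j+E_j+F_j,\qquad\rank A_j\le\mathsf N,\qquad\rank F_j\le m,\\
\|A_j\|\le H,\qquad\|E_j\|\le(2H)^{-4k},
\end{gather*}
and that $\sigma_{\mathsf N-m}(M_jM_{j+1})\ge1/H$ for $j<k$. Then
\[
\sigma_{\mathsf N-4km}(M_1\cdots M_k)\ge\tfrac12(2H^2)^{-k}.
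\]
\end{lem}

\begin{proof}
We first show that if $\rank A\le\mathsf N$, then
\begin{equation}
\label{eq:frob}
\|A\|\,\sigma_{\mathsf N-i-j}(BAC)\ge\sigma_{\mathsf N-i}(BA)\,\sigma_{\mathsf N-j}(AC).
\end{equation}
Call the two factors on the right $x$ and $y$, and assume that they are positive. The range of $A$ contains a subspace of dimension $\mathsf N-i$ on which $\|Bv\|\ge x\|v\|/\|A\|$. It also contains the image under $AC$ of a subspace of dimension $\mathsf N-j$ on which $\|ACv\|\ge y\|v\|$. These two subspaces of the range meet in dimension at least $\mathsf N-i-j$, which proves \eqref{eq:frob}.

The product $M_jM_{j+1}$ differs from $A_jA_{j+1}$ by an operator of rank at most $2m$ and one of norm at most $3H(2H)^{-4k}$. Hence $\sigma_{\mathsf N-3m}(A_jA_{j+1})\ge1/(2H)$. Induction using \eqref{eq:frob} gives
\[
\sigma_{\mathsf N-3(k-1)m}(A_1\cdots A_k)\ge(2H^2)^{-k}.
\]
Finally, $M_1\cdots M_k-A_1\cdots A_k$ is the sum of an operator of rank at most $km$ and one of norm at most $k(2H)^{-3k}\le\frac12(2H^2)^{-k}$.
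\end{proof}

\section{Estimates on the short-time propagator}
\label{s:short}

The following proposition contains all the information about the flow at times up to $\tau_0$. What matters is that the same number $N_I$ appears in both parts.

\begin{prop}
\label{p:short}
For each $0<a<\theta/4$ there is $\delta\in(\frac{19}{40},\frac12)$ such that the following holds for all $\rho$, $I$ and $\epsilon>0$, when $h$ is small enough and $\tau_0/8\le\tau\le\tau_0$.
\begin{enumerate}
\item[(a)] If $\Pi,\Pi'\in\Psi_\delta$ are supported in $\cC(\rho,I)$, then $\Pi U_\tau\Pi'=A+E+F$, where
\begin{gather*}
\rank A\le(1+\epsilon)N_I,\qquad\rank F\le\epsilon N_I,\\
\|A\|\le e^{-(\chi/2-a)\tau},\qquad\|E\|\le e^{-(\chi+\theta)\tau/2}.
\end{gather*}
\item[(b)] If $\Pi\in\Psi_\delta$ is supported in a fixed compact set and equals $1$ on $\cC(1,I)$, then
\[
\sigma_j(\Pi U_\tau\Pi)\ge e^{-(\chi/2+a)\tau},\qquad j\le(1-\epsilon)N_I .
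\]
\end{enumerate}
\end{prop}

We choose $\delta$ so close to $\frac12$ that
\begin{equation}
\label{eq:eta}
h^{-(d+2)\eta}\le e^{a\tau/4}\qquad\text{for }\tau\ge\tau_0/8 .
\end{equation}
It suffices to prove the proposition for small $\epsilon$, and with $C\epsilon$ in place of $\epsilon$ in the conclusions.

Take the boxes of \S\ref{s:box}. Call $\Omega_i$ {\em good} if $|\log J_\tau(x_i)-\chi\tau|\le a\tau$, and {\em bad} otherwise. Up to time $\tau$, the orbit of a point of $2\Omega_i$ stays within distance $o(1)$ of the orbit of $x_i$. So $\log J_\tau$ varies by $o(\tau)$ on $2\Omega_i$. By \eqref{eq:birk} and bounded overlap,
\begin{equation}
\label{eq:bad}
\sum_{\Omega_i\text{ bad}}|\Omega_i|=o(1).
\end{equation}

Let $\widetilde L$ be the map $\varphi_\tau$ on $3\Omega_i$, written in charts adapted to $x_i$ and to $\varphi_\tau(x_i)$. Its differential at the origin is a map $L$ as in \S\ref{s:model}, with
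\[
\|\Theta^{-1}\|\le Ce^{-\theta\tau},\qquad C^{-1}J_\tau(x_i)\le|\det\Theta|\le CJ_\tau(x_i).
\]

\begin{lem}
\label{l:lin}
For $v\in\CIc(2\Omega_i)$,
\[
\|v\circ\widetilde L^{-1}-U_Lv\|\le Ch^{3/10}\left(\|hD_sv\|+\ell^{-1}\|hD_zv\|\right).
\]
\end{lem}

\begin{proof}
Since $\widetilde L$ preserves $\alpha$ and $\partial_s$, it has the form $(f(z),s+f_0(z))$, with $f_0(0)=0$ and $df_0=f^*(p\cdot dq)-p\cdot dq$. The linear part of $f$ preserves $p\cdot dq$, and the second derivatives of $f$ are $\OO(e^{\Lambda\tau})$. Hence $df_0=\OO(e^{2\Lambda\tau}|z|^2)$, and on $3\Omega_i$
\begin{equation}
\label{eq:near}
L^{-1}\widetilde L(z,s)=\left(z+\OO(e^{2\Lambda\tau}\ell^2),\ s+\OO(e^{2\Lambda\tau}\ell^3)\right).
\end{equation}
This map is also $o(1)$-close to the identity in $C^1$. So its linear interpolations with the identity are injective, with Jacobians close to $1$. Both $L$ and $\widetilde L$ preserve volume, so the left-hand side in the lemma equals $\|v-v\circ L^{-1}\widetilde L\|$. Integrating along the interpolation bounds this by
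\[
Ce^{2\Lambda\tau}\left(\ell^2\|D_zv\|+\ell^3\|D_sv\|\right).
\]
It remains to note that $e^{2\Lambda\tau}\ell^3/h\le h^{3/10}$.
\end{proof}

We will also use the inequalities $h^{3/10}\le e^{-12\Lambda\tau}$ and $\ell e^{-\Lambda\tau}\ge h^{19/40}\ge h^\delta$.

\begin{proof}[Proof of Proposition \ref{p:short}(a)]
{\em Localization.} Choose a partition of unity $\vartheta_i$ with $\supp\vartheta_i\subset(1+2\epsilon)\Omega_i$. Choose also functions $f_i$ equal to $1$ on $\frac54\Omega_i$ and supported in $\frac32\Omega_i$, and $f_i'$ equal to $1$ on $\frac74\Omega_i$ and supported in $2\Omega_i$. All of them can be taken with derivatives of order $k$ bounded by $C_k\ell^{-k}$. Then they, and their compositions with $\varphi_{-\tau}$, lie in $\Psi_\delta$. Put
\[
W_i:=\vartheta_i\Pi'f_i,\qquad Y_i:=(f_i'\circ\varphi_{-\tau})\,\Pi\,(f_i\circ\varphi_{-\tau}).
\]
The number of boxes is polynomial in $1/h$, so
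\[
\Pi U_\tau\Pi'=\sum_iY_iU_\tau W_i+\OO(h^\infty).
\]
Each summand maps $L^2(2\Omega_i)$ to $L^2(\varphi_\tau(2\Omega_i))$, and so will each piece into which we split it. By bounded overlap, the norm of a sum of such pieces is at most $C$ times the largest of their norms. We may therefore work with one box, in the two adapted charts.

On the support of $W_i$ we have $|\xi_s|\le C$ and $|\xi_z|\le C\ell$. Hence Lemma \ref{l:lin} lets us replace $U_\tau$ by $U_L$, with an error $\OO(h^{3/10})$.

Let $b\in\CIc(\RR^d)$ be even and equal to $1$ on the unit ball. Let $R=C_\rho h^\delta$ with $C_\rho$ large, and let $\beta\in\CIc(\RR\setminus0;[0,1])$ equal $1$ near $I$. Set
\[
B:=b\big(h(D_q+pD_s)/R\big)\,\beta(hD_s),\qquad B':=b(hD_p/R).
\]
The formula for $\zeta$ in \S\ref{s:box} shows that the symbols of $B$ and $B'$ equal $1$ near $\cC(\rho,I)$. So $BW_i-W_i$ and $Y_iB'-Y_i$ are negligible, and
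\begin{equation}
\label{eq:red}
Y_iU_\tau W_i=Y_i\,B'U_LB\,W_i+\OO(h^{3/10}).
\end{equation}

{\em Expansion in the normal variable.} By \eqref{eq:dict} and \eqref{eq:tensor}, for fixed $\omega$ the operator $B'U_LB$ is $\beta(\omega)$ times the tensor product of a unitary operator in $u$ with
\[
g\longmapsto|\det\Theta|^{-\frac12}\,b(\omega y/R)\,\tilde g(\Theta^{-1}y),\qquad\tilde g:=b(hD_y/R)g .
\]
We have $\sup|\partial^j\tilde g|\le C_j(R/h)^{|j|+d/2}\|g\|$. On the support of $b(\omega y/R)$ we have $|y|\le CR$, and hence $|\Theta^{-1}y|\le Ce^{-\theta\tau}R$.

Expand $\tilde g$ at $0$ to order $m$. The coefficient $\partial^j\tilde g(0)$ is a multiple of $\langle g,\psi_j\rangle$, where $\psi_j$ is a profile as in \S\ref{s:model} with $\varsigma=h/R$. Since $R^2/h=\OO(h^{-2\eta})$, we get
\begin{equation}
\label{eq:taylor}
B'U_LB=\sum_{|j|<m}Z_jS_{\psi_j}\beta(hD_s)+\OO\left(J_\tau(x_i)^{-\frac12}h^{-d\eta}(e^{-\theta\tau}h^{-2\eta})^m\right),
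\end{equation}
with $\|Z_j\|\le CJ_\tau(x_i)^{-1/2}h^{-d\eta}$.

The range of $W_i$ consists of functions supported in $(1+2\epsilon)\Omega_i$. By Lemma \ref{l:count}(i), each operator $Y_iZ_jS_{\psi_j}\beta(hD_s)W_i$ changes negligibly when a projection $S^+$ is inserted after $Z_j$. If the supports of $\beta$ and $\beta'$ are close enough to $I$, the rank of this projection is at most
\begin{equation}
\label{eq:rk}
(1+C\epsilon)\,N_I\,|\Omega_i|/\Vol X .
\end{equation}

{\em Summation.} For good boxes take $m=1$, and let $A$ be the sum of the resulting finite rank operators. By \eqref{eq:rk}, $\rank A\le(1+C\epsilon)N_I$. By \eqref{eq:eta},
\[
\|A\|\le Ce^{-(\chi-a)\tau/2}e^{a\tau/4}\le e^{-(\chi/2-a)\tau}.
\]
The remainder in \eqref{eq:taylor} is then $\OO(e^{-(\chi/2+\theta-a)\tau})$.

For bad boxes fix $m$ with $m\theta/2\ge\chi+\theta$, and let $F$ be the sum of the resulting finite rank operators. By \eqref{eq:bad} and \eqref{eq:rk}, $\rank F=o(N_I)$. Since $J_\tau\ge1/C$, the remainder in \eqref{eq:taylor} is $\OO(e^{-(\chi+\theta-a)\tau})$.

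These remainders and the errors in \eqref{eq:red} make up $E$. As $a<\theta/4$, the bound on $E$ follows for small $h$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:short}(b)]
Take $\psi(y)=(\pi h)^{-d/4}e^{-|y|^2/2h}$. Take $\beta$ supported in the interior of $I$, with $\int|\omega|^d\beta^2\ge(1-\epsilon)\int_I|\omega|^d$. For each good inner box, let $\mathcal V_i$ be the subspace given by Lemma \ref{l:count}(ii) for $(1-4\epsilon)\Omega_i$. By \eqref{eq:bad},
\[
\sum_i\dim\mathcal V_i\ge(1-C\epsilon)N_I .
\]
An element of $\mathcal V_i$ has the form $v_i=Q(u,\omega)\psi(y)$. Put $v_i':=(\mathcal D_\Theta Q)\,\psi$, so that $\|v_i'\|=\|v_i\|$. By \eqref{eq:tensor}, $S_\psi U_Lv_i=c_iv_i'$, where
\[
c_i=\langle\mathcal D_\Theta\psi,\psi\rangle=\frac{2^{d/2}|\det\Theta|^{-1/2}}{\det(1+\Theta^{-T}\Theta^{-1})^{1/2}}\ge C^{-1}e^{-(\chi+a)\tau/2}.
\]

By \eqref{eq:local}, $v_i$ is negligible outside $(1-3\epsilon)\Omega_i$. We apply \eqref{eq:local} again, this time to $v_i'=c_i^{-1}S_\psi U_Lv_i$, using \eqref{eq:near} and $\ell e^{-\Lambda\tau}\ge h^{19/40}$. It shows that $v_i'$ is negligible outside $\widetilde L((1-2\epsilon)\Omega_i)$.

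We multiply $v_i$ by a smooth cutoff supported in $(1-\epsilon)\Omega_i$ and equal to $1$ on $(1-2\epsilon)\Omega_i$. We multiply $v_i'$ by the image of this cutoff under $\widetilde L$. Both changes are negligible, and we now regard $v_i$ and $v_i'$ as functions on $X$. The $v_i$ have disjoint supports, and so do the $v_i'$.

Since $\psi$ is a Gaussian and $h^\delta\gg h^{1/2}$, \eqref{eq:dict} shows that $v_i$ and $v_i'$ are microlocalized in $|\zeta|\le\frac12h^\delta$, $\omega\in\supp\beta$. Hence $\Pi v_i-v_i$ and $\Pi^*v_i'-v_i'$ are negligible. From \eqref{eq:dict} and $|p|\le C\ell$ we also get
\[
\|hD_sv_i\|+\ell^{-1}\|hD_zv_i\|\le C\|v_i\| .
\]
For $v=\sum v_i$ and $v'=\sum v_i'$, Lemma \ref{l:lin} therefore gives
\[
\langle\Pi U_\tau\Pi v,v'\rangle=\sum_i\left(c_i+\OO(h^{3/10})\right)\|v_i\|^2+\OO(h^\infty)\|v\|^2 .
\]
Here $h^{3/10}=o(c_i)$ and $\|v'\|\le2\|v\|$. So $\|\Pi U_\tau\Pi v\|\ge e^{-(\chi/2+a)\tau}\|v\|$ on a space of dimension $\sum\dim\mathcal V_i$.
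\end{proof}

\section{Proof of the main estimate}

\subsection{Sketch of the proof}
Write $t=k\tau$, where $\tau$ is in the range of Proposition \ref{p:short} and $k$ is bounded in terms of $K$. A state which leaves $\cC(\rho,I)$ never comes back. So we may insert cutoffs at the intermediate times, and the localized propagator becomes a product of $k$ factors.

By part (a) of the proposition, each factor is essentially of rank $N_I$. By part (b) at time $2\tau$, the product of two consecutive factors loses almost none of this rank. Lemma \ref{l:aval} then shows that the whole product does not lose it either. Since $k$ is bounded, the tolerance $a$ can be chosen after $k$.

\subsection{Insertion of cutoffs}

\begin{lem}
\label{l:return}
For every $\rho$ there is $\rho'>\rho$ with the following property. Let $I$ lie in the interior of $I'$. Suppose that $\Pi_1,\Pi_2\in\Psi_\delta$ are supported in $\cC(\rho,I)$, and that $\Pi\in\Psi_\delta$ equals $1$ on $\cC(\rho',I')$. Then for any fixed $K$,
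\[
\Pi_1U_t(1-\Pi)U_{t'}\Pi_2=\OO(h^\infty),\qquad0\le t,t'\le K\log(1/h).
\]
\end{lem}

\begin{proof}
Choose $T$ so that $\Phi_T$ expands $\zeta_+$ and contracts $\zeta_-$ by a factor of at least $16$. For a large constant $\rho_1$ and $0\le j\le C\log(1/h)$, let
\[
\Gamma_j:=\left\{|\zeta_-|\le\rho_1h^\delta+\tfrac14|\zeta_+|,\quad\dist(\omega,I)\le(j+1)h^\delta+|\zeta_+|\right\}.
\]
Points of $\Phi_T(\Gamma_j)$ satisfy both inequalities defining $\Gamma_{j+1}$ with a margin of at least $\frac18(h^\delta+|\zeta_+|)$. If $\rho_1$ is large in terms of $\rho$, the same is true of $\Phi_s(\cC(\rho,I))$ and $\Gamma_0$, for $0\le s\le T$.

On $\Gamma_j$ we have $\langle\xi\rangle\le C(1+|\zeta_+|)$ and $|\zeta|\le C(h^\delta+|\zeta_+|)$. The splitting of $\zeta$ is continuous in $x$. Therefore a displacement by $ch^\delta$ changes $\omega$ and $|\zeta_\pm|$ by at most $(Cc+o(1))(h^\delta+|\zeta_+|)$. Since $\Phi_T$ is Lipschitz, for small $c$ it maps the $ch^\delta$-neighbourhood of $\Gamma_j$ into the interior of $\Gamma_{j+1}$.

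Let $B_j\in\Psi_\delta$ equal $1$ on $\Gamma_j$ and be supported in that neighbourhood. Uniformly in $j$ and $0\le s\le T$,
\[
(1-B_0)U_s\Pi_2=\OO(h^\infty),\qquad(1-B_{j+1})U_TB_j=\OO(h^\infty).
\]
Put $e_j:=\|(1-B_j)U_{s+jT}\Pi_2\|$. Then $e_{j+1}\le Ce_j+\OO(h^\infty)$. As $C^j$ is polynomially bounded in $1/h$, every $e_j$ is negligible. Thus $U_{t'}\Pi_2=BU_{t'}\Pi_2+\OO(h^\infty)$, where $B$ is one of the $B_j$.

The same argument for the reversed flow, applied to $\Pi_1^*$, gives $\Pi_1U_t=\Pi_1U_t\widetilde B+\OO(h^\infty)$. The support of $\widetilde B$ is described by the same inequalities, with $\zeta_+$ and $\zeta_-$ exchanged.

On the intersection of the two supports, $|\zeta_\pm|\le2\rho_1h^\delta+\frac12|\zeta_\mp|$. Hence $|\zeta|\le8\rho_1h^\delta$ and $\dist(\omega,I)=o(1)$ there. With $\rho'=9\rho_1$, the operator $\widetilde B(1-\Pi)B$ is negligible.
\end{proof}

\subsection{End of the proof}
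Let $\log r\le t\le K\log r$, and put
\[
k:=\lceil4t/\tau_0\rceil,\qquad\tau:=t/k .
\]
Then $\tau_0/8\le\tau\le\tau_0/4$ and $2\le k\le k_0$, where $k_0$ depends only on $K$ and $\Lambda$. Fix
\[
a:=\min\left(\epsilon/10,\ \theta/(30k_0)\right),
\]
and take $\delta$ from Proposition \ref{p:short}. Let $\epsilon_1>0$ be small, and put
\[
I_0:=\{2\epsilon_1\le|\omega|\le1-2\epsilon_1\},\qquad I:=\{\epsilon_1\le|\omega|\le1-\epsilon_1\}.
\]

We choose $\Pi_0,\dots,\Pi_{k_0}\in\Psi_\delta$ inductively, all supported in a common set $\cC(\rho,I)$. The operator $\Pi_0$ equals $1$ on $\cC(1,I_0)$. Each $\Pi_{j+1}$ equals $1$ on the set $\cC(\rho',I')$ that Lemma \ref{l:return} associates with a set containing the supports of $\Pi_0,\dots,\Pi_j$. In particular, for $i<j$ both $\Pi_i\Pi_j$ and $\Pi_j\Pi_i$ equal $\Pi_i$ up to negligible errors.

Define
\[
M_j:=\Pi_{j-1}U_\tau\Pi_{j+1}\quad(1\le j<k),\qquad M_k:=\Pi_{k-1}U_\tau\Pi_0 .
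\]
Applying Lemma \ref{l:return} $k-1$ times, from left to right, gives
\begin{equation}
\label{eq:prod}
\Pi_0U_t\Pi_0=\Pi_0U_\tau\Pi_1U_\tau\cdots\Pi_{k-1}U_\tau\Pi_0+\OO(h^\infty)=M_1\cdots M_k+\OO(h^\infty).
\end{equation}

Multiply $M_jM_{j+1}$ by $\Pi_0$ on the left if $j>1$, and on the right if $j+1<k$. Up to negligible errors the result is $\Pi_0U_\tau\Pi_jU_\tau\Pi_0$, which is $\Pi_0U_{2\tau}\Pi_0$ by Lemma \ref{l:return}. Proposition \ref{p:short}(b) at time $2\tau$ therefore gives
\[
\sigma_i(M_jM_{j+1})\ge e^{-\chi\tau}e^{-3a\tau},\qquad i\le(1-\epsilon_1)N_{I_0}.
\]

Both $N_I$ and $N_{I_0}$ equal $(1+\OO(\epsilon_1))Wr^{d+1}$. By Proposition \ref{p:short}(a), the operators $e^{\chi\tau/2}M_j$ satisfy the hypotheses of Lemma \ref{l:aval} with
\[
H=e^{3a\tau},\qquad\mathsf N=\lceil(1+\epsilon_1)N_I\rceil,\qquad m=\OO(\epsilon_1\mathsf N).
\]
Indeed $e^{-\theta\tau/2}\le(2H)^{-4k}$ for small $h$, because $12ka<\theta/2$. If $\epsilon_1$ is small in terms of $\epsilon/k_0$, that lemma and \eqref{eq:prod} give
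\begin{equation}
\label{eq:sing}
\sigma_i(\Pi_0U_t\Pi_0)\ge e^{-(\chi/2+7a)t},\qquad i\le(1-\epsilon)Wr^{d+1}+1 .
\end{equation}
The negligible errors are harmless here, because $e^{-t}\ge h^K$.

Finally, apply \eqref{eq:spec} with $\beta\in\CIc((-1,1))$. Since $w(P)\beta(hP)=\beta(hP)$, we get $w(P)\Pi_0=\Pi_0+\OO(h^\infty)$, uniformly in $w$. The operator $\Pi_0$ is compactly microlocalized, so it has norm $\OO(r^N)$ from $L^2$ to $H^N$ and from $H^{-N}$ to $L^2$. As $\Pi_0\mathcal F\Pi_0$ has rank at most $(1-\epsilon)Wr^{d+1}$, \eqref{eq:sing} yields
\[
e^{-(\chi/2+7a)t}\le Cr^{2N}\|w(P)U_t-\mathcal F\|_{H^N\to H^{-N}}+\OO(h^\infty).
\]
Since $7a<\epsilon$, this implies \eqref{eq:main} for large $r$ and proves Theorem \ref{thm1}. \qed

\section{Proof of the bounds on the rate of mixing and on the number of resonances}

\subsection{The rate of mixing}
Let $\gamma'>\chi/2$. There cannot exist operators $\mathcal F(t)$ of uniformly bounded rank such that
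\begin{equation}
\label{eq:imposs}
\|U_t-\mathcal F(t)\|_{H^N\to H^{-N}}\le Ce^{-\gamma't},\qquad t\in\mathbb N .
\end{equation}
To see this, apply Theorem \ref{thm1} with $w=1$, $\epsilon<\min(1,\gamma'-\chi/2)$, $r=e^{t/K}$ and $K>2N/(\gamma'-\chi/2-\epsilon)$, and let $t\to\infty$.

Now fix $\chi/2<\gamma'<\gamma$. For a finite set $\Sigma\subset\Res(P)$, let $\mathcal F_\Sigma(t)$ be minus the sum of the residues of $e^{-i\lambda t}(P-\lambda)^{-1}$ at the points of $\Sigma$. Its rank is bounded independently of $t$.

Suppose that $(f,g)$ satisfies \eqref{eq:exp}. The Fourier--Laplace transform of $\rho_{f,g}$ is $\frac1i\langle(P-\lambda)^{-1}f,g\rangle$, where the pairing is bilinear. Comparing poles shows that the terms of \eqref{eq:exp} with $\Im\mu_j>-\gamma$ add up to $\langle\mathcal F_\Sigma(t)f,g\rangle$, for some finite $\Sigma$. Hence $(f,g)$ lies in one of the countably many closed sets
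\[
\Big\{(f,g):\ \sup_{t\ge0}e^{\gamma't}\,|\langle(U_t-\mathcal F_\Sigma(t))f,g\rangle|\le m\Big\},\qquad m\in\mathbb N .
\]
If one of these sets had an interior point, bilinearity would give a bound of the same kind on a neighbourhood of the origin. That is \eqref{eq:imposs} for some $N$. So all these sets are nowhere dense, and Baire's theorem gives $\nu_*\le\chi/2$.

For a space $\mathcal B$ as in the theorem, the inclusions factor as $H^N\subset\mathcal B\subset H^{-N}$ for some $N$. If the essential spectral radius of $U_1$ on $\mathcal B$ were less than $e^{-\gamma'}$, we could subtract the finite rank part corresponding to the eigenvalues of modulus at least $e^{-\gamma'}$. This would again give \eqref{eq:imposs}. Theorem \ref{thm2} is proved. \qed

\subsection{The number of resonances}
We need a crude a priori bound on the resolvent.

\begin{lem}
\label{l:apriori}
For each $B>0$ there are $N_0$ and $C$ such that every interval $[r,r+1]$, with $r$ large, contains a point $r_1$ for which
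\[
\|(P-\lambda)^{-1}\|_{H^{N_0}\to H^{-N_0}}\le\exp(r^C),\qquad\Re\lambda=\pm r_1,\quad|\Im\lambda|\le B .
\]
\end{lem}

\begin{proof}
We use the factorization in \cite[\S2.5, \S4.2]{JZ}, with semiclassical parameter $r^{-2}$. On a disc of any fixed radius centred at $r+iC_1$, with $C_1$ large, it gives
\[
(P-\lambda)^{-1}=\widetilde R(\lambda)\,(1+\mathsf K(\lambda))^{-1}
\]
on an anisotropic space lying between $H^{N_0}$ and $H^{-N_0}$. The families $\widetilde R$ and $\mathsf K$ are holomorphic. Their norms, the rank of $\mathsf K$ and the norms of the two inclusions are bounded by powers of $r$. Moreover $\log|\det(1+\mathsf K)|\le r^C$ on the disc, and $\log|\det(1+\mathsf K)|\ge-r^C$ at its centre.

Cartan's minimum modulus theorem \cite[\S11.3]{Le} gives $\log|\det(1+\mathsf K)|\ge-C'r^C$ on a smaller disc, outside a union of discs whose radii add up to less than $\frac14$. Choose $r_1$ so that the line $\Re\lambda=r_1$ avoids these discs. Cramer's rule then gives the bound on $\Re\lambda=r_1$, after increasing $C$. Complex conjugation gives it on $\Re\lambda=-r_1$.
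\end{proof}

We now prove Theorem \ref{thm3}. Fix $\chi/2<\gamma'<\gamma$, put $B=\gamma+1$, and increase $N$ so that $N\ge N_0$. For $0<\epsilon<\min(1,\gamma'-\chi/2)$, let
\[
w(\lambda):=\exp\left(-(\lambda/r')^{2m}\right),\qquad r':=(1+\epsilon)r,\qquad m:=\lceil(\log r)^2\rceil .
\]
Then $0\le w\le1$ on $\RR$, and $w=1+\OO(r^{-\infty})$ on $[-r,r]$. For $|\Im\lambda|\le B$ and $|\Re\lambda|\ge r/2$, the argument of $\lambda^{2m}$ is $o(1)$ modulo $2\pi$. Hence
\begin{equation}
\label{eq:w}
|w(\lambda)|\le C\exp\left(-\tfrac12|\lambda/r'|^{2m}\right),\qquad|\Im\lambda|\le B .
\end{equation}
It follows that $\check w(s):=\frac1{2\pi}\int w(\lambda)e^{i\lambda s}d\lambda=\OO(re^{-B|s|})$.

Let $t=K\log r$. Since $(P-\lambda)^{-1}=i\int_0^\infty e^{i\lambda s}U_s\,ds$ for $\Im\lambda>0$,
\[
\frac1{2\pi i}\int_{\RR+iB}w(\lambda)e^{-i\lambda t}(P-\lambda)^{-1}d\lambda=\int_0^\infty\check w(s-t)U_s\,ds=w(P)U_t+\OO(re^{-Bt}).
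\]

Take $r_1\in[(1+2\epsilon)r,(1+2\epsilon)r+1]$ from Lemma \ref{l:apriori}. We move the part $|\Re\lambda|\le r_1$ of the contour down to $\Im\lambda=-\gamma$. For $|\Re\lambda|\le N$ we follow instead a fixed path in $-\gamma\le\Im\lambda\le-\gamma'$ which avoids the poles.

When $|\Re\lambda|\ge r_1$ we have $|\lambda/r'|^{2m}\ge r^{c\log r}$ for some $c>0$. By \eqref{eq:w} and Lemma \ref{l:apriori}, the two vertical segments and the two remaining half-lines contribute $\OO(r^{-\infty})$. By \eqref{eq:poly}, the lower part of the contour contributes $\OO(r^{2N+1}e^{-\gamma't})$. The residues add up to an operator $\mathcal F$ of rank at most $N_\gamma(r_1)$. Thus
\[
\|w(P)U_t-\mathcal F\|_{H^N\to H^{-N}}\le Cr^{2N+1}e^{-\gamma't}+\OO(r^{-\infty}).
\]

Replacing $w$ by $1$ on $[-r,r]$ changes the left-hand side by $\OO(r^{-\infty})$. If we choose $K\ge1$ with
\[
K(\gamma'-\chi/2-\epsilon)>4N+1,
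\]
then for large $r$ the right-hand side is smaller than the bound in \eqref{eq:main}. Theorem \ref{thm1} forces
\[
N_\gamma\big((1+2\epsilon)r+1\big)\ge(1-\epsilon)Wr^{d+1}
\]
for all large $r$. Letting $\epsilon\to0$ proves Theorem \ref{thm3}. \qed

\end{document}
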